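\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\nclose}[1]{\langle\!\langle#1\rangle\!\rangle}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Wh}{Wh}

\title{Finitely dominated 2-complexes are homotopy finite}
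\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Wall's finiteness obstruction vanishes for every finitely dominated $2$-dimensional CW complex, whatever its fundamental group. It follows that every non-zero element of the reduced projective class group of a finitely presented group gives a complex that is dominated by a finite $2$-complex but is not homotopy equivalent to any $2$-complex. In particular, there are such complexes with finite cyclic fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the finiteness obstruction of $2$-dimensional CW complexes. A connected CW complex $X$ is \emph{finitely dominated} if it is a retract, up to homotopy, of a finite complex. Such a complex has a finitely presented fundamental group $G$, and the cellular chain complex of its universal cover is chain equivalent to a bounded complex of finitely generated projective $\Z G$-modules. The alternating sum of these modules is the \emph{finiteness obstruction} $\sigma(X)\in\widetilde K_0(\Z G)$.

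Wall~\cite{Wal65,Wal66} proved that $X$ is homotopy equivalent to a finite complex if and only if $\sigma(X)=0$. He also showed that every element of $\widetilde K_0(\Z G)$ is the obstruction of a complex of dimension $3$. A finitely dominated graph is clearly homotopy equivalent to a finite one, so the only dimension left undecided by his results is $2$. We settle this case:

\begin{theorem}\label{thm:introA}
Let $X$ be a connected, finitely dominated CW complex of dimension at most $2$. Then $\sigma(X)=0$, so $X$ is homotopy equivalent to a finite complex.
\end{theorem}

No assumption is made on $\pi_1X$, and $X$ need not be aspherical or locally finite.

For $n\geq3$, Wall showed that a complex dominated by an $n$-complex is homotopy equivalent to an $n$-complex. The case $n=2$, left open in~\cite[\S2]{Wal65}, is the $D(2)$ problem. Its finitely dominated case was studied by Dyer~\cite{Dye75} and J.~Cohen~\cite{JCo77}, and Theorem~\ref{thm:introA} answers it negatively over every group with non-trivial reduced projective class group.

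\begin{theorem}\label{thm:introB}
Let $G$ be a finitely presented group with $\widetilde K_0(\Z G)\neq0$, for instance $G=\Z/23$. There is a $3$-complex $X$ with $\pi_1X=G$ that is dominated by a finite $2$-complex, but is not homotopy equivalent to any $2$-complex, finite or infinite. The same holds for the wedge of $X$ with any finite number of $2$-spheres.
\end{theorem}

Counterexamples to the $D(2)$ problem have been found only recently. The counterexample to the Eilenberg--Ganea conjecture in~\cite{Ope26a} gives an aspherical one. A finite one is constructed in~\cite{Ope26b}, and finite ones with six cells are given by Bartholdi, Bridson, Mikhailov and Nicholson~\cite{BBMN26} and by Ivanov~\cite{Iva26}. These are built over particular infinite groups, whereas the obstruction in Theorem~\ref{thm:introB} is defined over every finitely presented group, and is already non-zero over finite cyclic groups. Our examples are not homotopy finite, so they do not decide the $D(2)$ problem for \emph{finite} complexes with finite fundamental group. Nor do we claim that the finite complex in Theorem~\ref{thm:introA} can be taken to be $2$-dimensional; Wall's theorem provides one of dimension at most $3$.

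Both theorems are deduced from Theorem~\ref{thm:relative}, a relative statement that holds over an arbitrary group. That statement also restricts the Whitehead torsion of a relative $2$-complex.

The proof is a tower argument. Towers were introduced by Papakyriakopoulos~\cite{Pap57} and adapted to $2$-complexes and to equations over groups by Howie~\cite{How81}. Their use in dimension $2$ rests on the principle, due to Adams~\cite{Ada55} and Strebel~\cite{Str74}, that homologically independent $2$-cells stay independent in suitable covers. The $2$-cells of $X$ are not independent, so we enclose all the $2$-cycles in a subcomplex that is never cut in the course of the tower. Each cover creates new copies of this subcomplex. We arrange that $G$ permutes the new copies freely, and then replace their fundamental groups by free pronilpotent groups. As a result, they contribute only free modules at the top of the tower.

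\subsection{Structure of the paper}
Section~\ref{sec:reduction} translates the problem into a question about killing a normal subgroup with independent relators. Section~\ref{sec:back} collects what we need on derivations, polynomial functions, pronilpotent groups and graphs of spaces. The tower is built in Section~\ref{sec:main}, where we prove Theorem~\ref{thm:relative} and then Theorems~\ref{thm:introA} and~\ref{thm:introB}. Section~\ref{sec:ex} contains examples and the application to Whitehead torsion.

\section{On the second homology of a relative 2-complex}\label{sec:reduction}

Modules are left modules, and homology has integer coefficients. We write $\widetilde X$ for the universal cover of $X$.

\begin{definition}
A \emph{relative $2$-complex over $G$} is a pair $(X,K)$ of connected CW complexes such that every cell of $X-K$ has dimension at most $2$, and the inclusion induces an isomorphism $G=\pi_1K\to\pi_1X$.
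\end{definition}

After collapsing a forest into $K$ we may assume, and always will, that $X-K$ has no $0$-cells. The boundary map $C_2(\widetilde X,\widetilde K)\to C_1(\widetilde X,\widetilde K)$ is then onto, so its kernel $H_2(\widetilde X,\widetilde K)$ is a projective $\Z G$-module. If $X-K$ has finitely many cells, then this module is stably free. We want the same conclusion when it is merely finitely generated.

\begin{definition}\label{def:admissible}
A semidirect product $\Gamma=\Lambda\rtimes G$ is \emph{admissible} if $\Lambda$ is the normal closure in $\Gamma$ of a finite set, $H_2(\Lambda)=0$, and $\Lambda^{\ab}$ is a projective $\Z G$-module.
\end{definition}

\begin{definition}\label{def:independent}
Let $E$ be a group containing $G$, let $\theta\colon E\to G$ be a retraction, and let $N=\ker\theta$. Elements $r_1,\dots,r_m\in N$ are \emph{independent} if their classes form a basis of a free direct summand of the $\Z G$-module $N^{\ab}$.

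Let $\Gamma=\Lambda\rtimes G$. We say that $\Lambda$ \emph{can be killed independently} if there are a finitely generated free group $F$, a homomorphism $\theta\colon\Gamma*F\to G$ extending the projection $\Gamma\to G$, and independent elements $r_1,\dots,r_m\in\ker\theta$ whose normal closure in $\Gamma*F$ contains $\Lambda$.
\end{definition}

\begin{proposition}\label{prop:reduction}
Let $(X,K)$ be a relative $2$-complex over $G$, and suppose that $Q=H_2(\widetilde X,\widetilde K)$ is finitely generated. Then there is an admissible $\Gamma=\Lambda\rtimes G$ such that $\Lambda$ can be killed independently and $[Q]=[\Lambda^{\ab}]$ in $\widetilde K_0(\Z G)$.
\end{proposition}

\begin{proof}
Since $\widetilde K$ is simply connected, $Q$ is the cokernel of $\pi_2K\to\pi_2X$. We can therefore add finitely many cells of $X$ to $K$ to obtain a subcomplex $Y$ for which $\pi_2Y\to\pi_2X$ is onto. Let $\Gamma=\pi_1Y$. The inclusions $K\subset Y\subset X$ give a splitting $\Gamma=\Lambda\rtimes G$, where $\Lambda$ is the fundamental group of the preimage $\hat Y$ of $Y$ in $\widetilde X$. The group $\Gamma$ is generated by $G$ and finitely many other elements. These may be taken in $\Lambda$, and then they normally generate it.

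The map $H_2(\hat Y)\to H_2(\widetilde X)$ is injective, because $X-Y$ has no $3$-cells. Its composition with the Hurewicz map $\pi_2Y\to H_2(\hat Y)$ is onto. Hence $H_2(\hat Y)\to H_2(\widetilde X)$ is an isomorphism and the Hurewicz map is onto. By Hopf's theorem, $H_2(\Lambda)=0$.

The exact sequence of the pair $(\widetilde X,\hat Y)$ now gives $\Lambda^{\ab}=H_1(\hat Y)\cong H_2(\widetilde X,\hat Y)$ and $H_1(\widetilde X,\hat Y)=0$. Thus $\Lambda^{\ab}$ is the kernel of a surjection $C_2(\widetilde X,\hat Y)\to C_1(\widetilde X,\hat Y)$ of free modules, so it is projective, and $\Gamma$ is admissible. Moreover $H_2(\hat Y,\widetilde K)\cong Q$ and $H_1(\hat Y,\widetilde K)\cong\Lambda^{\ab}$, so there is an exact sequence
\[0\to Q\to C_2(\hat Y,\widetilde K)\to C_1(\hat Y,\widetilde K)\to\Lambda^{\ab}\to0.\]
The middle terms are finitely generated and free, whence $[Q]=[\Lambda^{\ab}]$.

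Let $Z=Y\cup X^{(1)}$ and let $\hat Z$ be its preimage in $\widetilde X$. Then $\pi_1Z=\Gamma*F_\infty$ for a free group $F_\infty$, and $N_\infty=\pi_1\hat Z$ is the kernel of $\theta\colon\pi_1Z\to\pi_1X=G$. Let $\mathcal R\subset N_\infty$ be a family of elements representing the attaching maps of the $2$-cells of $X-Z$. As $H_2(\hat Z)\to H_2(\widetilde X)$ is onto, the connecting map $H_2(\widetilde X,\hat Z)\to H_1(\hat Z)$ is an isomorphism. In other words, $\mathcal R$ gives a $\Z G$-basis of $N_\infty^{\ab}$.

Each of the finitely many normal generators of $\Lambda$ is a product of conjugates of elements of $\mathcal R^{\pm1}$. These expressions involve finitely many $r_1,\dots,r_m\in\mathcal R$, and they take place in $\Gamma*F$ for a finitely generated free factor $F$ of $F_\infty$. Let $N=N_\infty\cap(\Gamma*F)$. Composing $N^{\ab}\to N_\infty^{\ab}$ with a coordinate projection gives a map $N^{\ab}\to\Z G^m$ that sends $r_1,\dots,r_m$ to the standard basis. So these elements are independent.
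\end{proof}

\section{Background}\label{sec:back}

The lower central series of a group $V$ is written $V=\gamma_1V\geq\gamma_2V\geq\cdots$. The standard basis of $\Z G^m$ is $e_1,\dots,e_m$.

\subsection{Derivations}
Let $M$ be a module over a group $E$. A \emph{derivation} is a map $d\colon E\to M$ with $d(xy)=d(x)+x\,d(y)$. If $r\in E$ acts trivially on $M$, then
\begin{equation}\label{eq:conj}
d(uru^{-1})=u\,d(r)\qquad\text{for all }u\in E.
\end{equation}
A derivation on a free product can be prescribed freely on the factors. For a subgroup $G\leq E$, we write $\Der_G(E,M)$ for the group of derivations that vanish on $G$.

Suppose that $\theta\colon E\to G$ is a retraction with kernel $N$, and that $M$ is a $\Z G$-module on which $E$ acts through $\theta$. Every derivation $E\to M$ restricts to a $\Z G$-linear map $N^{\ab}\to M$, and this gives an isomorphism
\begin{equation}\label{eq:represent}
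\Der_G(E,M)\cong\Hom_{\Z G}(N^{\ab},M).
\end{equation}
In particular, $r_1,\dots,r_m\in N$ are independent if and only if some derivation $d\colon E\to\Z G^m$ satisfies $d(r_j)=e_j$ for all $j$.

\begin{lemma}\label{lem:abelianisation}
Let $\Gamma=\Lambda\rtimes G$ and $E=\Gamma*F*V_1*\cdots*V_s$, where $F$ is free of rank $f$. Let $\theta\colon E\to G$ extend the projection of $\Gamma$ and be trivial on each $V_v$, and let $N=\ker\theta$. Then
\[N^{\ab}\cong\Lambda^{\ab}\oplus\Z G^f\oplus\bigoplus_{v=1}^s\Z G\otimes_\Z V_v^{\ab},\]
naturally in the groups $V_v$.
\end{lemma}

\begin{proof}
For a $\Z G$-module $M$, restriction to the free factors identifies $\Der_G(E,M)$ with $\Hom_{\Z G}(\Lambda^{\ab},M)\oplus M^f\oplus\bigoplus_v\Hom(V_v,M)$. By~\eqref{eq:represent}, the two modules in the statement represent the same functor.
\end{proof}

\subsection{Polynomial functions}
We use polynomial functions in the sense of Passi~\cite{Pas79}. Let $\pi$ be a group and $I\subset\Z\pi$ its augmentation ideal. A function from $\pi$ to an abelian group is \emph{polynomial of degree at most $k$} if its linear extension vanishes on $I^{k+1}$. This property is preserved by left and right translations and by automorphisms of $\pi$. A product of rational-valued polynomial functions is polynomial, because the diagonal map of $\Z\pi$ sends $I$ into $I\otimes\Z\pi+\Z\pi\otimes I$. If $I^kM=0$, then every derivation $\pi\to M$ is polynomial of degree at most $k$, because its linear extension is $\Z\pi$-linear on $I$.

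\begin{definition}
For $k\geq1$, let $\pi_{(k)}$ be the set of $x\in\pi$ such that $h(x)=h(1)$ for every polynomial function $h\colon\pi\to\Z$ of degree at most $k$. By the invariance just noted, $\pi_{(k)}$ is a characteristic subgroup, and all these functions factor through $T_k=\pi/\pi_{(k)}$.
\end{definition}

\begin{lemma}\label{lem:poly}
\begin{enumerate}
\item\label{it:nilp} The group $T_k$ is torsion-free and nilpotent.
\item\label{it:abel} If $\pi^{\ab}$ is free abelian, then $\pi\to\pi^{\ab}$ factors through $T_k$.
\item\label{it:interp} If $S\subset T_k$ is finite and $t\in S$, then some polynomial function $T_k\to\Z$ is equal to $1$ at $t$ and to $0$ on $S-\{t\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\gamma_{k+1}\pi\subset1+I^{k+1}$, so $T_k$ is nilpotent. Suppose that $x^n\in\pi_{(k)}$ for some $n\geq1$, and that $h$ has degree at most $k$. Then $i\mapsto h(x^i)$ is a periodic polynomial on $\Z$, hence constant. Thus $x\in\pi_{(k)}$, which proves~\eqref{it:nilp}. Homomorphisms $\pi\to\Z$ have degree at most $1$, which gives~\eqref{it:abel}.

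For each $t'\in S-\{t\}$, choose a polynomial function $h\colon T_k\to\Z$ with $n=h(t)-h(t')>0$. The binomial coefficient $\binom{h-h(t')}{n}$ is an integer-valued polynomial function, equal to $1$ at $t$ and to $0$ at $t'$. The product of these functions satisfies~\eqref{it:interp}.
\end{proof}

\subsection{Free pronilpotent groups}
Let $F_n$ be the free group on $x_1,\dots,x_n$, where $0\leq n<\infty$. We regard $\widehat F_n=\varprojlim F_n/\gamma_kF_n$ as an abstract group. The following is a special case of a result in~\cite[\S13]{Bou77}.

\begin{theorem}\label{thm:bousfield}
For all $k$, the map $F_n/\gamma_kF_n\to\widehat F_n/\gamma_k\widehat F_n$ is an isomorphism.
\end{theorem}

So $\widehat F_n^{\ab}=\Z^n$, and any assignment of elements of a nilpotent group to $x_1,\dots,x_n$ extends uniquely to a homomorphism from $\widehat F_n$. We will need to lift homomorphisms along $\widehat F_n\to\Z^n$. The first case below is the familiar lower central series argument of Stallings~\cite{Sta65}.

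\begin{lemma}\label{lem:lift}
A homomorphism $\alpha\colon U\to\Z^n$ lifts to a homomorphism $U\to\widehat F_n$ in each of the following cases:
\begin{enumerate}
\item\label{it:lift1} $H_2(U)=0$ and $U^{\ab}$ is free abelian;
\item\label{it:lift2} $U$ is a normal subgroup of a group $V\cong\widehat F_c$, the quotient $V/U$ is torsion-free nilpotent, and $\alpha$ vanishes on $\gamma_lV$ for all large $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We lift successively through the extensions $F_n/\gamma_{k+1}F_n\to F_n/\gamma_kF_n$, which are central with finitely generated free abelian kernel. In case~\eqref{it:lift1} there is no obstruction, since $H^2(U;\Z)=0$.

In case~\eqref{it:lift2}, for a subgroup $U'\leq V$ containing some $\gamma_lV$, put
\[\mathcal H(U')=\varinjlim_l H^2(U'/\gamma_lV;\Z).\]
It is enough to show that $\mathcal H(U)=0$. For then a homomorphism $U\to F_n/\gamma_kF_n$ that kills some $\gamma_lV$ lifts to a homomorphism $U\to F_n/\gamma_{k+1}F_n$ that kills some $\gamma_{l'}V$.

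A central extension of the free nilpotent group $V/\gamma_lV$ has class at most $l$, so it splits when pulled back to $V/\gamma_{l+1}V$. Hence $\mathcal H(V)=0$. By Theorem~\ref{thm:bousfield} the group $V/U$ is finitely generated, so there is a chain $V=U_0\rhd U_1\rhd\cdots\rhd U_a=U$ with infinite cyclic quotients. Suppose that $\mathcal H(U_i)=0$, and let $t$ generate $U_i/U_{i+1}$. The direct limit of the Wang sequences is an exact sequence
\[\mathcal H(U_i)\longrightarrow\mathcal H(U_{i+1})\xrightarrow{\ t-1\ }\mathcal H(U_{i+1}),\]
so $t-1$ is injective on $\mathcal H(U_{i+1})$. On the other hand, a nilpotent group acts nilpotently on each homology group of a normal subgroup~\cite[Chapter~I, \S4]{HMR75}. By the universal coefficient theorem, $t-1$ is therefore nilpotent on each $H^2(U_{i+1}/\gamma_lV;\Z)$. So every element of $\mathcal H(U_{i+1})$ is killed by a power of $t-1$, and $\mathcal H(U_{i+1})=0$.
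\end{proof}

\subsection{Graphs of spaces}\label{ssec:graphs}
In this paper, a \emph{graph of spaces} is a connected space $B$ obtained from a disjoint union of connected aspherical complexes, its \emph{vertex spaces}, by attaching arcs, its \emph{edges}, along their endpoints. Collapsing each vertex space to a point gives the \emph{underlying graph}. All paths in $B$ are understood to be finite concatenations of edges and of paths in vertex spaces. A connected cover of $B$ is again a graph of spaces, and the union of the vertex spaces and edges over a connected subgraph is $\pi_1$-injective.

Suppose that the underlying graph is finite and that the basepoint $b$ lies in the vertex space $B_0$. Choose a basepoint in every other vertex space $B_1,\dots,B_s$. In each vertex space, choose paths from the basepoint to the ends of the incident edges, and choose a maximal tree in the underlying graph. These choices give a decomposition
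\begin{equation}\label{eq:decomp}
\pi_1(B,b)=\pi_1B_0*F*\pi_1B_1*\cdots*\pi_1B_s,
\end{equation}
with $F$ finitely generated and free.

\begin{remark}\label{rmk:compatible}
Suppose that a based map of graphs of spaces sends edges to edges and vertex spaces to vertex spaces, and induces an isomorphism of the underlying graphs. Then the choices above can be pushed forward. In the resulting decompositions~\eqref{eq:decomp}, the induced homomorphism is the identity on $F$ and sends each vertex group into the corresponding vertex group.
\end{remark}

\section{Main theorem}\label{sec:main}

\begin{conv}
Until the end of the proof of Theorem~\ref{thm:groups}, we fix an admissible group $\Gamma=\Lambda\rtimes G$, and elements $\lambda_1,\dots,\lambda_q$ whose normal closure in $\Gamma$ is $\Lambda$. We write $P=\Lambda^{\ab}$. Being a projective $\Z G$-module, $P$ is free abelian.
\end{conv}

The levels of our tower are the following objects.

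\begin{definition}[System]\label{def:system}
A \emph{system} consists of:
\begin{itemize}
\item a graph of spaces $(B,b)$ with finite underlying graph, such that $\pi_1(B_0,b)=\Gamma$ and every other vertex group is isomorphic to some $\widehat F_n$;
\item a homomorphism $\theta$ from $E=\pi_1(B,b)$ to $G$ that extends the projection of $\Gamma$ and is trivial on the other vertex groups;
\item loops $\rho_1,\dots,\rho_m$ in $B$, a surjection $\kappa\colon\{1,\dots,\mu\}\to\{1,\dots,m\}$, and for each $i\leq\mu$ a path $\upsilon_i$ from $b$ to the initial point of $\rho_{\kappa(i)}$.
\end{itemize}
The loops $\omega_i=\upsilon_i\,\rho_{\kappa(i)}\,\upsilon_i^{-1}$ are the \emph{lassos} of the system. For each $j\leq m$ choose $i_j\in\kappa^{-1}(j)$, and put $r_j=[\omega_{i_j}]\in E$. We require that:
\begin{enumerate}
\item\label{it:s1} the elements $r_1,\dots,r_m$ lie in $\ker\theta$ and are independent;
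\item\label{it:s2} the elements $\lambda_1,\dots,\lambda_q$ lie in the subgroup generated by $[\omega_1],\dots,[\omega_\mu]$;
\item\label{it:s3} every edge of $B$ is traversed by some lasso.
\end{enumerate}
The \emph{length} of the system is the total number of times that the lassos traverse an edge. Its \emph{size} is the total number of vertices and edges of the underlying graph.
\end{definition}

Changing $i_j$ conjugates $r_j$, so Condition~\eqref{it:s1} does not depend on this choice. By Condition~\eqref{it:s3}, a system of length $L$ has size at most $2L+1$.

Given a system, we write
\[N=\ker\theta,\qquad\pi=N/\nclose{r_1,\dots,r_m},\qquad\Pi=E/\nclose{r_1,\dots,r_m}=\pi\rtimes G,\]
where the normal closure is taken in $E$. By Condition~\eqref{it:s2}, $\Lambda$ has trivial image in $\Pi$. By Condition~\eqref{it:s1}, the classes of the $r_j$ span a direct summand $R\cong\Z G^m$ of $N^{\ab}$. The module $N^{\ab}$ is projective by Lemma~\ref{lem:abelianisation}, so $\pi^{\ab}=N^{\ab}/R$ is projective, and in particular free abelian.

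Let $I$ be the augmentation ideal of $\Z\pi$. A $\Z\Pi$-module $M$ is \emph{unipotent} if $I^kM=0$ for some $k$. In that case the image $\bar\pi$ of $\pi$ in $\operatorname{Aut}(M)$ is nilpotent, and so is $M\rtimes\bar\pi$. A derivation $E\to M$ defines a homomorphism $N\to M\rtimes\bar\pi$, and therefore vanishes on $\gamma_lN$ for all large $l$.

\begin{lemma}\label{lem:solve}
Let $M$ be a unipotent $\Z\Pi$-module.
\begin{enumerate}
\item\label{it:prescribe} For all $z_1,\dots,z_m\in M$, there is $d\in\Der_G(E,M)$ with $d(r_j)=z_j$ for each $j$.
\item\label{it:onto} If $M\to M''$ is a surjection of $\Z\Pi$-modules, then $\Der_G(\Pi,M)\to\Der_G(\Pi,M'')$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $E$ as in~\eqref{eq:decomp}. Since $\Lambda$ acts trivially on $M$, we have $\Der_G(\Gamma,M)=\Hom_{\Z G}(P,M)$. A derivation on a vertex group $\widehat F_n$ is the same as a homomorphism $\widehat F_n\to M\rtimes\bar\pi$ that lifts the action. By Theorem~\ref{thm:bousfield}, it is determined by its values on $x_1,\dots,x_n$, and these are arbitrary. Thus
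\[\Der_G(E,M)\cong\Hom_{\Z G}(P,M)\oplus M^a,\]
naturally in $M$, where $a$ does not depend on $M$. As $P$ is projective, $\Der_G(E,-)$ is exact on unipotent modules.

Consider the natural map $\mathrm{ev}_M\colon\Der_G(E,M)\to M^m$ given by evaluation at $r_1,\dots,r_m$. If $IM=0$, it is onto by~\eqref{eq:represent} and independence. In general it is onto by induction, using the sequence $0\to IM\to M\to M/IM\to0$. This proves~\eqref{it:prescribe}. By~\eqref{eq:conj}, the kernel of $\mathrm{ev}_M$ is $\Der_G(\Pi,M)$, so~\eqref{it:onto} follows from~\eqref{it:prescribe} and the snake lemma.
\end{proof}

The group $G$ acts on $\pi$ by conjugation, and hence on each quotient $T_k=\pi/\pi_{(k)}$. The next lemma is what makes $G$ permute the new copies of $\Lambda$ freely. Its proof ends with a norm argument, as in Smith theory.

\begin{lemma}\label{lem:stabiliser}
Let $x\in\pi$. Either the image of $x$ in $T_k$ is trivial for all $k$, or it has trivial stabiliser in $G$ for all large $k$.
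\end{lemma}

\begin{proof}
Suppose that $x$ is non-trivial in $T_{k_0}$. Let $S_k\leq G$ be the stabiliser of its image in $T_k$, so that $S_k\geq S_{k+1}$.

Fix $k\geq k_0$. Let $J_k$ be the quotient of $\Z\pi$ by the common kernel of all polynomial functions $\pi\to\Z$ of degree at most $k$. It is a unipotent $\Z\Pi$-module, on which $\pi$ acts by left multiplication and $G$ acts by conjugation. The element $x-1\in J_k$ is non-zero. The formula $\delta(y)=y\cdot1-1$ defines an element $\delta\in\Der_G(\Pi,J_k)$.

Let $M=\Z G\otimes_\Z J_k$ with the diagonal action, where $\pi$ acts trivially on $\Z G$. This module is unipotent, and the augmentation of $\Z G$ gives a surjection $M\to J_k$. By Lemma~\ref{lem:solve}\eqref{it:onto}, $\delta$ lifts to some $\delta'\in\Der_G(\Pi,M)$. The restriction of $\delta'$ to $\pi$ is polynomial of degree at most $k+1$. Additive maps $M\to\Z$ separate the points of $M$, so this restriction factors through $T_{k+1}$. Since $\delta'$ vanishes on $G$, we obtain
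\[g\,\delta'(x)=\delta'(gxg^{-1})=\delta'(x)\qquad\text{for all }g\in S_{k+1}.\]
Now $M$ is a direct sum of copies of $J_k$ that are permuted freely by $G$, and $\delta'(x)\neq0$. This has two consequences. First, $S_{k+1}$ is finite. Second, if $g\in S_{k+1}$ has prime order $p$, then $\delta'(x)\in(1+g+\cdots+g^{p-1})M$, and therefore
\begin{equation}\label{eq:norm}
x-1\in(1+g+\cdots+g^{p-1})J_k.
\end{equation}

Suppose that no $S_k$ is trivial. These groups are nested and eventually finite, so they all contain a common element $g$ of prime order $p$. Then~\eqref{eq:norm} holds for all $k\geq k_0$. By Lemma~\ref{lem:poly}\eqref{it:interp}, there is a polynomial function $h_0\colon\pi\to\Z$ that factors through $T_{k_0}$ and has $h_0(x)=1$ and $h_0(1)=0$. Put
\[h(y)=\prod_{i=0}^{p-1}h_0(g^iyg^{-i}).\]
This is a $g$-invariant polynomial function with $h(1)=0$, and $h(x)=1$ because $g\in S_{k_0}$. For large $k$ it induces a $g$-invariant additive map $J_k\to\Z$ that sends $x-1$ to $1$. But by~\eqref{eq:norm}, any such map sends $x-1$ to a multiple of $p$. This is a contradiction.
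\end{proof}

We now describe one step of the tower.

\begin{construction}\label{const:cover}
Fix a system. For each visit of a lasso to $B_0$, choose a loop that follows the lasso up to that visit and then goes to $b$ inside $B_0$. Changing the last segment multiplies the class $w\in E$ of this loop on the right by an arbitrary element of $\Gamma$, so we may assume that $w\in N$. There are finitely many such elements $w$. By Lemma~\ref{lem:stabiliser} we can choose $k\geq1$ so that the image of each of them in $T=T_k$ either is trivial or has trivial stabiliser in $G$.

Let $\psi\colon E\to T\rtimes G$ be the quotient map and let $E'=\psi^{-1}(G)$. This subgroup contains $\Gamma$ and all conjugates of the $r_j$. In the based cover of $B$ corresponding to $E'$, the base vertex space is therefore a copy of $B_0$, and each lasso $\omega_i$ lifts to a based loop $\omega_i'$. Let $B'$ be the union of the base vertex space with all the edges that the $\omega_i'$ traverse and all the vertex spaces that they visit. This is a graph of spaces with finite underlying graph, and $E_1=\pi_1B'$ is a subgroup of $E'$.
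\end{construction}

\begin{lemma}\label{lem:vertexgroups}
Let $U\leq E_1$ be the group of a vertex space of $B'$ other than the base one. Then $U\leq N$, and one of the following holds:
\begin{enumerate}
\item $U$ is conjugate in $E$ to $\Lambda$;
\item $U$ is the kernel of $\psi\colon V\to T$, for a subgroup $V\leq N$ isomorphic to some $\widehat F_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the vertex space does not lie over $B_0$, then $U=E'\cap V$ for a conjugate $V$ of a non-base vertex group of $B$. Since $V\leq N$, we have $\psi(V)\leq T$, and the second case holds.

If it lies over $B_0$, then it is reached by one of the visits in Construction~\ref{const:cover}, and up to conjugacy $U=E'\cap w\Gamma w^{-1}$ for the corresponding $w\in N$. The vertex space is not the base one, so $w\notin E'$. Thus $t=\psi(w)$ is non-trivial and has trivial stabiliser. For $\gamma\in\Gamma$ we have $\psi(w\gamma w^{-1})=t\,\theta(\gamma)\,t^{-1}$. This lies in $G$ exactly when $\theta(\gamma)$ commutes with $t$, that is, when $\gamma\in\Lambda$. Hence $U=w\Lambda w^{-1}$.
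\end{proof}

\begin{lemma}\label{lem:step}
There is a system of the same length as the given one whose underlying graph is that of $B'$.
\end{lemma}

\begin{proof}
\textbf{The lifted lassos.} Let $\upsilon_i'$ be the based lift of $\upsilon_i$. Enumerate the distinct pairs $(\kappa(i),\text{ endpoint of }\upsilon_i')$ by $a=1,\dots,m'$, and let $\kappa'(i)$ be the number of the pair given by $i$. If the $a$-th pair is $(j_a,y_a)$, let $\rho_a'$ be the lift of $\rho_{j_a}$ starting at $y_a$. This lift is closed, and $\omega_i'=\upsilon_i'\,\rho'_{\kappa'(i)}\,(\upsilon_i')^{-1}$.

For each $a$, choose $i$ with $\kappa'(i)=a$, and put $r_a'=[\omega_i']\in E_1$. Then
\[r_a'=u_a\,r_{j_a}u_a^{-1},\qquad\text{where }u_a=[\upsilon_i\,\upsilon_{i_{j_a}}^{-1}]\in E.\]
Write $\psi(u_a)=g_at_a$ with $g_a\in G$ and $t_a\in T$. If $a\neq a'$ and $j_a=j_{a'}$, then $y_a\neq y_{a'}$. This means that $E'u_a\neq E'u_{a'}$, and so $t_a\neq t_{a'}$.

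\textbf{Independence in the cover.} Let $W=\Z G^{m'}$. For $\ell\geq0$, let $M$ be the group of functions $h\colon T\rtimes G\to W$ such that
\[h(gz)=g\,h(z)\qquad\text{for all }g\in G,\ z\in T\rtimes G,\]
and such that $h|_T$ is polynomial of degree at most $\ell$. Such a function is determined by $h|_T$, which can be any polynomial function of degree at most $\ell$. Let $E$ act by $(y\cdot h)(z)=h(z\,\psi(y))$. This action preserves $M$: an element of $T$ translates $h|_T$, and an element $g\in G$ replaces it by $t\mapsto g\,h(g^{-1}tg)$. Moreover $I^{\ell+1}M=0$, so $M$ is a unipotent $\Z\Pi$-module.

By Lemma~\ref{lem:poly}\eqref{it:interp}, when $\ell$ is large there are $h_1,\dots,h_m\in M$ with $h_{j_a}(t_a)=g_a^{-1}e_a$ for every $a$. By Lemma~\ref{lem:solve}\eqref{it:prescribe}, there is a derivation $D\colon E\to M$ with $D(r_j)=h_j$ for every $j$. Evaluation at $1$ is an $E'$-equivariant map $M\to W$, where $E'$ acts on $W$ through $\theta$. Hence
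\[d\colon E_1\to W,\qquad d(y)=D(y)(1),\]
is a derivation. By~\eqref{eq:conj},
\begin{equation}\label{eq:newindependent}
d(r_a')=(u_a\cdot h_{j_a})(1)=h_{j_a}(g_at_a)=e_a.
\end{equation}
Since $M$ is unipotent, $D$ vanishes on $\gamma_lN$ for all large $l$, and so $d$ vanishes on $E_1\cap\gamma_lN$.

\textbf{Replacing the vertex groups.} Write $E_1=\Gamma*F*U_1*\cdots*U_s$ as in~\eqref{eq:decomp}. Each $U_v$ lies in $N$, so $d$ restricts to a homomorphism $U_v\to W$. As an abelian group, $W$ is free. Choose a finitely generated direct summand $A_v\cong\Z^{n_v}$ of this abelian group that contains $d(y)$ for every syllable $y\in U_v$ in the normal forms of $r_1',\dots,r_{m'}'$. Let $p_v\colon W\to A_v$ be a projection. By Lemma~\ref{lem:vertexgroups} and Lemma~\ref{lem:poly}\eqref{it:nilp}, the homomorphism $p_v\circ d\colon U_v\to A_v$ falls under one of the two cases of Lemma~\ref{lem:lift}. So it lifts to a homomorphism $\varphi_v\colon U_v\to\widehat F_{n_v}$.

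Realise each $\varphi_v$ by a map from the corresponding vertex space of $B'$ to a $K(\widehat F_{n_v},1)$, and reattach the edges of $B'$ along these maps. This gives a graph of spaces $B''$ with the same underlying graph and the same base vertex space as $B'$. It comes with a map $B'\to B''$, which induces
\[\varphi=\mathrm{id}_{\Gamma*F}*\varphi_1*\cdots*\varphi_s\colon\ E_1\longrightarrow E''=\Gamma*F*\widehat F_{n_1}*\cdots*\widehat F_{n_s}.\]
Let $\theta''\colon E''\to G$ agree with $\theta$ on $\Gamma*F$ and be trivial on the other factors, so that $\theta''\circ\varphi=\theta$ on $E_1$. Equip $B''$ with $\kappa'$ and with the images of the $\rho_a'$ and the $\upsilon_i'$. The length is unchanged, and Condition~\eqref{it:s3} of Definition~\ref{def:system} holds by construction. Condition~\eqref{it:s2} holds in $E_1$, because $E_1$ is a subgroup of $E$ containing $\Gamma$ and the $[\omega_i]$. It therefore holds in $E''$.

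To check Condition~\eqref{it:s1}, define a derivation $d''\colon E''\to W$ to be $d$ on $\Gamma*F$, and to be the abelianisation map $\widehat F_{n_v}\to A_v\subset W$ on each remaining factor. By the choice of the $A_v$, the derivations $d''\circ\varphi$ and $d$ agree on every syllable of every $r_a'$. Thus $d''(\varphi(r_a'))=e_a$ by~\eqref{eq:newindependent}, and the elements $\varphi(r_a')$ are independent.
\end{proof}

It remains to compute at the top of the tower.

\begin{theorem}\label{thm:groups}
Let $\Gamma=\Lambda\rtimes G$ be admissible. If $\Lambda$ can be killed independently, then $P=\Lambda^{\ab}$ is a stably free $\Z G$-module.
\end{theorem}

\begin{proof}
We first check that a system exists. Take $F$, $\theta$ and $r_1,\dots,r_m$ as in Definition~\ref{def:independent}. Attach to a $K(\Gamma,1)$ one edge for each generator of $F$, and let $\rho_j$ be a based loop representing $r_j$. Write each of $\lambda_1,\dots,\lambda_q$ as a product of elements $(ur_ju^{-1})^{\pm1}$. Take a lasso for each conjugate $ur_ju^{-1}$ that occurs, together with the loops $\rho_j$ themselves. After deleting the edges that no lasso traverses, we have a system. Let $L$ be its length.

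Among all systems of length $L$, choose one of maximal size, and apply Construction~\ref{const:cover} to it. By Condition~\eqref{it:s3} of Definition~\ref{def:system}, the map $B'\to B$ is surjective on underlying graphs. By Lemma~\ref{lem:step} and maximality, it is an isomorphism on underlying graphs. So Remark~\ref{rmk:compatible} gives decompositions
\[E_1=\Gamma*F*U_1*\cdots*U_s\ \leq\ E=\Gamma*F*V_1*\cdots*V_s,\qquad U_v\leq V_v,\]
for some free group $F$ of finite rank $f$. Let $C_v$ be the image of $U_v$ in $V_v^{\ab}$. The group $V_v^{\ab}$ is finitely generated and free abelian, so $C_v\cong\Z^{c_v}$ for some $c_v$. Let $N_1=N\cap E_1$. By Lemma~\ref{lem:abelianisation}, the image of $N_1^{\ab}$ in $N^{\ab}$ is
\[C=P\oplus\Z G^f\oplus\bigoplus_{v=1}^s\Z G\otimes_\Z C_v.\]

Recall that $R\cong\Z G^m$ is the submodule of $N^{\ab}$ spanned by the relators $r_1,\dots,r_m$ of the chosen system. Each $r_j$ is the class of a lasso, so it lies in $N_1$. Hence $R\subseteq C$. Conversely, $N_1$ lies in $N\cap E'$, which is the kernel of $N\to T$. By Lemma~\ref{lem:poly}\eqref{it:abel}, it has trivial image in $\pi^{\ab}=N^{\ab}/R$. Hence $C\subseteq R$. We conclude that
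\[P\oplus\Z G^{\,f+c_1+\cdots+c_s}\cong\Z G^m.\qedhere\]
\end{proof}

Combining Proposition~\ref{prop:reduction} with Theorem~\ref{thm:groups} gives our main result.

\begin{theorem}\label{thm:relative}
Let $G$ be a group and let $(X,K)$ be a relative $2$-complex over $G$. If the $\Z G$-module $H_2(\widetilde X,\widetilde K)$ is finitely generated, then it is stably free.\qed
\end{theorem}

The two theorems of the introduction follow.

\begin{proof}[Proof of Theorem~\ref{thm:introA}]
Let $K$ be the presentation complex of a finite presentation of $G=\pi_1X$. Choose a cellular map $K^{(1)}\to X$ that sends each generator to a loop representing it. Let $X'$ be the union of $K$ and the mapping cylinder of this map. Then $(X',K)$ is a relative $2$-complex over $G$. The $2$-cells of $K$ are attached along loops that are null-homotopic in the mapping cylinder, so $X'$ is homotopy equivalent to the wedge of $X$ with finitely many $2$-spheres. In particular, $X'$ is finitely dominated and $\sigma(X')=\sigma(X)$.

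The chain complex $C_*(\widetilde{X'},\widetilde K)$ is equivalent to the projective module $Q=H_2(\widetilde{X'},\widetilde K)$, placed in degree $2$. It is also equivalent to the mapping cone of $C_*(\widetilde K)\to C_*(\widetilde{X'})$, and hence to a bounded complex of finitely generated projective modules. So $Q$ is finitely generated and $[Q]=\sigma(X')-\sigma(K)=\sigma(X)$. By Theorem~\ref{thm:relative}, $\sigma(X)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introB}]
We use Wall's realisation of the obstruction~\cite{Wal65}. Let $e$ be an idempotent endomorphism of $\Z G^n$ whose image $Q$ is not stably free. Let $K$ be a finite $2$-complex with $\pi_1K=G$, and let $K'$ be the wedge of $K$ with $n$ copies of $S^2$. These spheres span a free submodule $\Z G^n\subset\pi_2K'$. Let $\varepsilon\colon K'\to K'$ be the identity on $K$ and be given by $e$ on the spheres, so that $\varepsilon\circ\varepsilon\simeq\varepsilon$ relative to $K$. Let $X$ be the mapping telescope of $K'\xrightarrow{\varepsilon}K'\xrightarrow{\varepsilon}\cdots$, with $K\times[0,\infty)$ collapsed to $K$.

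This is a $3$-complex with fundamental group $G$, and $H_*(\widetilde X,\widetilde K)$ is the module $Q$, concentrated in degree $2$. The maps $\varepsilon$ on the copies of $K'$ extend to a map $X\to K'$. Its composition with the inclusion of the first copy $K'\subset X$ is the identity on $K$ and on $H_*(\widetilde X,\widetilde K)$, so it is a homotopy equivalence. Thus $K'$ dominates $X$, and $\sigma(X)=[Q]\neq0$. The obstruction is a homotopy invariant, and is unchanged by wedging with finitely many $2$-spheres. The result now follows from Theorem~\ref{thm:introA}.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}[Cyclic groups]
Let $X$ be dominated by a finite $2$-complex, and suppose that $\pi_1X$ is finite cyclic. Dyer~\cite{Dye75} proved that $X$ is homotopy equivalent to a finite $2$-complex if and only if $\sigma(X)=0$. By Theorem~\ref{thm:introA}, allowing infinite complexes changes nothing: $X$ is homotopy equivalent to a $2$-complex if and only if $\sigma(X)=0$.

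For a prime $p$, the group $\widetilde K_0(\Z[\Z/p])$ is the ideal class group of $\Z[e^{2\pi i/p}]$~\cite{Rim59}, and this is trivial exactly when $p\leq19$~\cite[Chapter~11]{Was97}. So the finitely dominated $D(2)$ problem over $\Z/p$ has a positive answer for $p\leq19$ and a negative answer for every $p\geq23$.
\end{example}

\begin{example}[Stein surfaces]
A Stein manifold of complex dimension $2$ has the homotopy type of a CW complex of dimension at most $2$~\cite{AF59}. By Theorem~\ref{thm:introA}, every finitely dominated Stein surface has the homotopy type of a finite complex. The same holds for a finitely dominated manifold of any dimension that is built from handles of index at most $2$, possibly infinitely many.
\end{example}

Our last application concerns finite complexes.

\begin{example}[Whitehead torsion]
M.~Cohen~\cite{MCo77} asked which Whitehead torsions arise from a homotopy equivalence $K\subset L$ in which $L-K$ has dimension at most $2$, and Rothaus~\cite{Rot77} found torsions over finite groups that do not arise in this way. Theorem~\ref{thm:relative} gives an obstruction of a different kind. Bass, Heller and Swan constructed a surjection
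\[\beta\colon\Wh(G\times\langle t\rangle)\to\widetilde K_0(\Z G),\]
where $\langle t\rangle$ is infinite cyclic; see~\cite[Chapter~XII, \S7]{Bas68}. If $A\in GL_n(\Z G[t,t^{-1}])$ has entries in $\Z G[t]$, then the cokernel of $A$ acting on $\Z G[t]^n$ is a finitely generated projective $\Z G$-module, and $\beta[A]=[\coker A]$.

\begin{corollary}
Let $(L,K)$ be a relative $2$-complex over $G\times\langle t\rangle$ in which $L-K$ has finitely many cells. If $K\subset L$ is a homotopy equivalence, then $\beta(\tau(L,K))=0$.
\end{corollary}

\begin{proof}
The cells of $L-K$ give generators $x_1,\dots,x_n$ and relators $r_1,\dots,r_n$ over $G\times\langle t\rangle$, and $\tau(L,K)$ is, up to sign, the class of the boundary matrix $A$. After multiplying each $x_i$ by an element of $G\times\langle t\rangle$, we may assume that it is trivial in $\pi_1L$. Put $x_{i,j}=t^jx_it^{-j}$ and $r_{i,j}=t^jr_it^{-j}$. Each $r_i$ then lies in the free product of $G$ and the free group on the $x_{i,j}$. After conjugating the relators by powers of $t$, we may assume that they involve only letters $x_{i,j}$ with $j\geq0$. These changes do not affect the class of $A$, which now has entries in $\Z G[t]$.

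There is $c\geq0$ such that each of $x_1,\dots,x_n$ is a consequence, in this free product, of the $r_{i,j}$ with $|j|\leq c$. Conjugating by powers of $t$, and then deleting the letters of negative index, we see that
\[\big\langle\,G,\ x_{i,j}\ (j\geq0)\ \big|\ r_{i,j}\ (j\geq0),\ x_{i,j}\ (0\leq j<c)\,\big\rangle\]
is a relative presentation of $G$. Attaching its cells to a $K(G,1)$ gives a relative $2$-complex over $G$. The boundary map of this relative complex is the surjection $\Z G[t]^n\oplus\Z G^{nc}\to\Z G[t]^n$ given by $A$ and the inclusion. Since $A$ is injective, the kernel $Q$ of this map is isomorphic to the kernel of the surjection $\Z G^{nc}\to\coker A$. Thus $Q\oplus\coker A\cong\Z G^{nc}$. By Theorem~\ref{thm:relative} the module $Q$ is stably free, so $[\coker A]=0$.
\end{proof}

For instance, $\widetilde K_0(\Z[\Z/23])\cong\Z/3$. So all the torsions over $\Z/23\times\Z$ that are realised by relative $2$-complexes lie in a subgroup of index $3$.
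\end{example}

\end{document}
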